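\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tr}{{}^{\mathrm{t}}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}

\title{Small equivalences of integral quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\footnotetext{MSC~$2020$: 11E12, 11H55, 11D09, 11G50.}

\begin{abstract}
We determine the best exponent in Masser's search bound for the equivalence of integral quadratic forms, up to an absolute additive constant. Let $A$ and $B$ be nonsingular symmetric integer matrices of size $n\ge3$, with entries at most $H$ in absolute value. If they are equivalent over $\Z$, we produce an equivalence with entries at most $c(n)H^{n+C}$, where $C$ is absolute. We also give pairs for which every equivalence has an entry of size at least $H^{n-1}/c(n)$. The exponent previously known, due to Li \& Margulis (2016), is cubic in $n$. As a further consequence, the integral orthogonal group of $A$ is generated by matrices with entries at most $c(n)H^{Cn}$. The proofs combine the quadratic Siegel's lemma in a glued unimodular lattice with an elementary sieve.
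\end{abstract}

\maketitle

\section{Introduction}
Let $n\ge3$ be an integer and $A,B\in\mathrm{M}_n(\Z)$ be nonsingular symmetric matrices. They are called equivalent if the equation
\[\tr XAX=B\]
has a solution $X\in\GL_n(\Z)$. Write $\Vert X\Vert$ for the largest absolute value of the entries of $X$, and let $H\ge\max(\Vert A\Vert,\Vert B\Vert)$. Throughout, $c(n)$ denotes a positive number depending only on $n$, which may change from line to line. When $A$ is definite, every solution satisfies $\Vert X\Vert\le c(n)H^{n/2}$. When $A$ is indefinite the solutions are infinite in number, and one asks for a bound on the smallest.

In 1972 Siegel gave such a bound, exponential in a power of $H$~\cite{si}. Masser conjectured that a bound $c(n)H^{\kappa}$ holds, with $\kappa$ depending only on $n$~\cite{ma}. Dietmann proved this for ternary forms~\cite{di1}, and then for a class of forms with cube-free determinant~\cite{di2}. The general case was settled in 2016 by Li and Margulis, using homogeneous dynamics and automorphic representations. In the simplified form recorded in~\cite[\S~1]{cal}, their bound reads
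\[\Vert X\Vert\le c(n)\left(\Vert A\Vert\,\Vert B\Vert\right)^{13n^3/40}\]
\cite[Theorem 1]{lm}. Calder\'on extended it to $S$-integral equivalence~\cite{cal}. These results leave open the order of growth of the infimum $\kappa(n)$ of the admissible exponents.

We show here that $\kappa(n)=n+O(1)$.

\begin{theo}\label{thm1}
There is an absolute constant $C$ with the following property. For every $n\ge3$, if the nonsingular symmetric matrices $A,B\in\mathrm{M}_n(\Z)$ are equivalent and $\Vert A\Vert,\Vert B\Vert\le H$, then there exists $X\in\GL_n(\Z)$ such that
\[\tr XAX=B\quad\text{and}\quad\Vert X\Vert\le c(n)H^{n+C}.\]
\end{theo}

\begin{theo}\label{thm2}
For every $n\ge3$ and every sufficiently large $H$, there exist equivalent symmetric matrices $A,B\in\mathrm{M}_n(\Z)$ of signature $(n-1,1)$, with $\Vert A\Vert,\Vert B\Vert\le H$, such that every solution $X\in\GL_n(\Z)$ of $\tr XAX=B$ satisfies $\Vert X\Vert\ge H^{n-1}/c(n)$.
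\end{theo}

Thus the exponent for indefinite forms is asymptotically twice the exponent $n/2$ which suffices for definite ones. The extra size is forced by congruences. Kamber and Varj\'u found a phenomenon of the same kind for lifts from $\mathrm{SL}_n(\Z/q\Z)$~\cite{kv}.

Li and Margulis also proved that the group $\mathrm{O}_A(\Z)$ of solutions of $\tr XAX=A$ is generated by its elements with $\Vert X\Vert\le c(n)\Vert A\Vert^{3n^4}\vert\det A\vert^{n^6}$ (\cite[Theorem 2]{lm}, again as quoted in~\cite{cal}). Here too the exponent can be made linear.

\begin{theo}\label{thm3}
There is an absolute constant $C$ such that, for every $n\ge3$ and every nonsingular symmetric $A\in\mathrm{M}_n(\Z)$, the group $\mathrm{O}_A(\Z)$ is generated by its elements with $\Vert X\Vert\le c(n)\Vert A\Vert^{Cn}$.
\end{theo}

For $n=3,4$, Theorems~\ref{thm1} and~\ref{thm3} follow from the two results of Li and Margulis just quoted. For $n\ge5$ our proofs use no automorphic input. The matrices $A$ and $B$ give two Euclidean norms on one lattice, and for each of them we split off a small hyperbolic plane. We glue the two complements, as in~\cite{ni}, into a unimodular lattice whose maximal isotropic sublattices encode rational isometries. The quadratic Siegel's lemma gives a reduced basis of this lattice. A sieve in the manner of Ekedahl~\cite{ek} then selects a small rational isometry which is a single neighbour step in the sense of Kneser~\cite{kn}, and two Eichler transvections make it integral. Congruences to a large modulus are imposed only in a bounded number of directions, so their cost is a power of $H$ independent of $n$. Effective rational equivalences with denominator prime to a given number were obtained earlier by Chan, Gao and Li, using the Cayley transform~\cite{cgl}.

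We begin with the lower bound, which is shorter. The general statement behind the upper bounds is given in \S~\ref{sec3} and proved in \S~\ref{sec4}.

\section{Proof of Theorem~\ref{thm2}}\label{sec2}
\subsection{The transvections}\label{sub21}
Let $Q$ be a nondegenerate quadratic form in characteristic $0$ and put $b(x,y)=Q(x+y)-Q(x)-Q(y)$. For a non-zero isotropic vector $e$ and $x\in e^\perp$, the Eichler transvection~\cite{ei}
\begin{equation}\label{eich}
E_{e,x}(v)=v+b(v,e)x-b(v,x)e-Q(x)b(v,e)e
\end{equation}
is an isometry of determinant $1$ fixing $e$. We have $E_{e,x}E_{e,y}=E_{e,x+y}$, $E_{\lambda e,x}=E_{e,\lambda x}$ and $gE_{e,x}g^{-1}=E_{ge,gx}$ for any isometry $g$. If $v,v_0$ are isotropic and $b(v,e)=b(v_0,e)=t\ne0$, then $v=E_{e,x}(v_0)$ with $x=(v-v_0)/t$.

In the rest of this section, $Q(x)=\tr x\eta x$ with $\eta=\mathrm{diag}(1,\ldots,1,-1)$. We write $\mathbf e_1,\ldots,\mathbf e_n$ for the canonical basis of $\Z^n$, and a star denotes the dual for the pairing $\tr x\eta y$. A sign matrix is a diagonal matrix with diagonal entries $\pm1$.

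\begin{lemma}\label{lem21}
There is a product $g_0$ of transvections $E_{e,x}$, with $e,x\in\Z^n$, such that $g_0-\epsilon$ has rank at least $n-1$ for every sign matrix $\epsilon$.
\end{lemma}
\begin{proof}
These products form a group. Its Zariski closure contains all the complex transvections attached to $\mathbf e_1+\mathbf e_n$ and $\mathbf e_1-\mathbf e_n$, so it is the irreducible variety $\mathrm{SO}(Q)$. Each of the two components of the complex orthogonal group contains an element with at most one eigenvalue equal to $1$. For each $\epsilon$, the rank condition therefore defines a non-empty open subset of $\mathrm{SO}(Q)$.
\end{proof}

Fix $g_0$, and an odd prime $\ell$ modulo which these ranks are still at least $n-1$. Both depend only on $n$.

\subsection{The lattices}
Let $h>\ell$ be a prime number and
\[L_0=\{x\in\Z^n\,;\ x_1+hx_2+\cdots+h^{n-1}x_n\equiv0\bmod h^n\}.\]
The vectors $h\mathbf e_i-\mathbf e_{i+1}$ ($i<n$) and $h\mathbf e_n$ form a basis of $L_0$. If $U_0$ is the matrix with these columns, then $U_0/h$ and its inverse have operator norm at most $2$.

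\begin{lemma}\label{lem22}
For every isometry $\gamma$ of $L_0$ there is $\lambda\in\{1,-1\}$ with $(\gamma-\lambda)L_0^*\subset L_0$.
\end{lemma}
\begin{proof}
The congruence defining $L_0$ reads $\tr x\eta w\equiv0\bmod h^n$, where $Q(w)\equiv1\bmod h$. Hence $L_0\otimes\Z_h=h^n\Z_hw\perp w^\perp$, and $L_0^*/L_0$ is cyclic of order $h^{2n}$, generated by $w/h^n$. An isometry acts on it by a scalar $\lambda$ with $\lambda^2\equiv1\bmod h^{2n}$.
\end{proof}

Put $L_1=\bigoplus_i\ell^i\Z\mathbf e_i$ and $L=L_0\cap L_1$.

\begin{lemma}\label{lem23}
Every isometry of $L$ preserves $L_0$ and is congruent modulo $\ell$ to a sign matrix.
\end{lemma}
\begin{proof}
The lattices $L$ and $L_0$ agree away from $\ell$. Over $\Z_\ell$, the isometry preserves each module $\ell^{-i}L_1\cap\ell^iL_1^*=\bigoplus_j\ell^{\vert i-j\vert}\Z_\ell\mathbf e_j$ for $1\le i\le n$. So it preserves their sum $\Z_\ell^n=L_0\otimes\Z_\ell$, and each line $\F_\ell\mathbf e_i$ modulo $\ell$. It acts on this line by $\pm1$, since $Q(\mathbf e_i)=\pm1$.
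\end{proof}

Choose an integer $k$ with $k\equiv1\bmod\ell$ and $k\equiv0\bmod h^n$. Replace each factor $E_{e,x}$ of $g_0$ by $E_{e,kx}$. This gives an isometry $g$ of $\Z^n$ with $g\equiv g_0\bmod\ell$ and $g\equiv1\bmod h^n$. In particular $gL_0=L_0$. The lattices $L$ and $L'=gL$ both have index $\ell^{n(n+1)/2}$ in $L_0$. By the Hermite normal form they have basis matrices $U$ and $U'$ such that $U/h$, $U'/h$ and their inverses are bounded by $c(n)$. The matrices $A=\tr U'\eta U'$ and $B=\tr U\eta U$ are equivalent, and $\Vert A\Vert,\Vert B\Vert\le c(n)h^2$.

\subsection{Conclusion}
Let $X\in\GL_n(\Z)$ satisfy $\tr XAX=B$. Then $\gamma=U'XU^{-1}$ is an isometry of $Q$ with $\gamma L=L'$ and $\Vert\gamma\Vert\le c(n)\Vert X\Vert$. By Lemma~\ref{lem23} applied to $g^{-1}\gamma$, it preserves $L_0$ and is congruent to $g_0\epsilon$ modulo $\ell$, for a sign matrix $\epsilon$. So $\gamma-1$ and $\gamma+1$ have rank at least $n-1$. Lemma~\ref{lem22} now gives $\gamma-\lambda=U_0Z\,\tr U_0\eta$, where $Z$ is an integer matrix of rank at least $n-1$. It follows that $\bigwedge^{n-1}(\gamma-\lambda)$ has operator norm at least $h^{2(n-1)}/c(n)$.

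On the other hand, an element $\gamma$ of $\mathrm{O}(n-1,1)$ has singular values $T,1,\ldots,1,T^{-1}$ with $T\ge1$. The largest singular value of $\gamma-\lambda$ is then at most $2T$, and the others are at most $2$. Hence $T\ge h^{2(n-1)}/c(n)$. By Bertrand's postulate we may take $h^2$ within a factor $c(n)$ of $H$, with $\Vert A\Vert,\Vert B\Vert\le H$. Theorem~\ref{thm2} follows.

\section{Extended statement}\label{sec3}
From now on, a lattice is a free $\Z$-module $L$ of finite rank with a nondegenerate quadratic form $Q\colon L\to\Z$. We define $b$ as in \S~\ref{sub21}, write $L^\#$ for the dual of $L$ with respect to $b$, and put $\det L=[L^\#:L]$ and $L_p=L\otimes\Z_p$.

A majorant of $L$ is a Euclidean norm $\vert\cdot\vert$ on $L_\R$ such that $b(x,y)=\langle Jx,y\rangle$ for an orthogonal involution $J$. For a subgroup $G$ of a lattice, $\vol G$ is the covolume of $G$ in its real span, with $\vol\{0\}=1$. For any majorant we have $\vert b(x,y)\vert\le\vert x\vert\vert y\vert$ and $\vol L=\sqrt{\det L}$. Twisting a majorant by a real isometry of $Q$ gives another majorant. If $\sigma$ is an isometry between two quadratic spaces with majorants, then $\sigma^{-1}$ is the adjoint of $\sigma$ composed with the two involutions. Hence the operator norms satisfy $\Vert\sigma^{-1}\Vert_{\mathrm{op}}=\Vert\sigma\Vert_{\mathrm{op}}\ge1$.

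Two equivalent matrices define two majorants of the same lattice. A small equivalence is an isometry that brings these majorants close together.

\begin{theo}\label{thm4}
There is an absolute constant $C$ with the following property. Let $L$ be an indefinite lattice of rank $n\ge5$, let $R\ge2$ and $1\le\rho\le R$. Let $\vert\cdot\vert$ and $\vert\cdot\vert'$ be two majorants of $L$, both satisfying
\begin{equation}\label{hyp}
\vol G\ge R^{-1}\rho^{-\rk G}\quad\text{for every subgroup $G$ of $L^\#$.}
\end{equation}
Then there is an isometry $\gamma$ of $L$ such that
\[\forall\,x\in L_\R,\quad\vert\gamma x\vert\le c(n)R^C\rho^n\sqrt{\det L}\;\vert x\vert'.\]
\end{theo}

No assumption is made on the relative position of the two majorants. Theorem~\ref{thm1} will come from the case $\rho=R$, and Theorem~\ref{thm3} from the case $\rho=1$.

\section{Construction of small isometries}\label{sec4}
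\subsection{Notation}
We write $x\preceq y$, or $y\succeq x$, when $x\le c(n)R^Cy$ for an absolute constant $C$. A vector is called small if its norm is $\preceq1$. The number of times such estimates are multiplied together will not depend on $n$.

For a lattice $M$ and a prime $p$, let $\Gamma_p(M)$ be the group of isometries $g$ of $M\otimes\Q_p$ such that $(g-1)M_p^\#\subset M_p$. It is open, and its elements preserve every module between $M_p$ and $M_p^\#$. By~\eqref{eich}, it contains $E_{e,x}$ whenever $e,x\in M_p$.

We use the Chinese remainder theorem in the following form. If non-empty open subsets of $\Q_p^k$ are given for all $p$, and almost all of them contain $\Z_p^k$, then some point of $\Q^k$ lies in all of them.

A Lagrangian of a unimodular lattice of rank $2m$ is a primitive totally isotropic subgroup of rank $m$. A hyperbolic basis is a basis $(u_i,v_i)_{1\le i\le m}$ with $b(u_i,v_j)=\delta_{ij}$ and $b(u_i,u_j)=b(v_i,v_j)=0$. Every Lagrangian is spanned by the $v_i$ of some hyperbolic basis.

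\subsection{Preparatory statements}
The first lemma is a weak form of the quadratic Siegel's lemma of Cassels~\cite{cas} and Gaudron and R\'emond~\cite{gr}, and we recall its short proof. Its constant is unaffected when the norm is twisted by a real isometry of $Q$. This uniformity, used in~\cite[\S~2]{ga} for approximation on spheres, lets us apply it to majorants in arbitrary position.

\begin{lemma}\label{siegel}
Let $G$ be a lattice of rank $k$, with a Euclidean norm such that $\vert b(x,y)\vert\le\vert x\vert\vert y\vert$. If $G$ has a non-zero isotropic vector, it has one of norm at most $c(k)\max(1,\vol G)$.
\end{lemma}
\begin{proof}
Let $u$ be a shortest one and assume $\vert u\vert\ge1$. For $x\in G\setminus\R u$, let $\bar x$ be the Euclidean projection of $x$ orthogonal to $u$. The vector
\[Q(x)u-b(x,u)x=Q(\bar x)u-b(\bar x,u)\bar x\]
is isotropic. If it is non-zero, then $\vert u\vert\le\frac32\vert\bar x\vert^2\vert u\vert$. If it is zero, then all of $x+\Z u$ is isotropic, so $\vert u\vert^2\le\vert\bar x\vert^2+\vert u\vert^2/4$. In both cases $\vert\bar x\vert^2\ge2/3$. Now apply Minkowski's theorem to the projection of $G$, whose volume is $\vol G/\vert u\vert$.
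\end{proof}

The next statement is the classical reduction theory of a split orthogonal group.

\begin{lemma}\label{reduced}
Let $\Lambda$ be a unimodular lattice of rank $2m$ which has a Lagrangian. For any majorant, $\Lambda$ has a hyperbolic basis with $\vert u_i\vert\vert v_i\vert\le c(m)$ for all $i$.
\end{lemma}
\begin{proof}
Let $u_1$ be a shortest non-zero isotropic vector. Since $\vol\Lambda=1$, Lemma~\ref{siegel} gives $\vert u_1\vert\le c(m)$. The lattice $(\Lambda\cap u_1^\perp)/\Z u_1$ is unimodular and has a Lagrangian. The quotient norm is a majorant of it, because it identifies the quotient with the $J$-stable Euclidean complement of $u_1$ and $Ju_1$. Take a basis of it by induction. Lift each of its vectors $\bar w$ to a vector $w$ whose Euclidean component along $u_1$ has length at most $\vert u_1\vert/2$. As $w$ is isotropic, we have $\vert u_1\vert\le\vert w\vert$, and so $\vert w\vert\le2\vert\bar w\vert/\sqrt3$. We obtain $u_i,v_i$ for $i\ge2$ with $\vert u_i\vert\vert v_i\vert\le c(m)$, and hence $\vert u_i\vert,\vert v_i\vert\le c(m)/\vert u_1\vert$.

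The orthogonal complement of these vectors in $\Lambda$ has a hyperbolic basis $u_1,v_1$. Put $y=Ju_1/\vert u_1\vert^2$. Then $Q(y)=0$, $b(y,u_1)=1$, and $\vert b(y,w)\vert\le1/2$ for each lift $w$. The vector
\[y_1=y-\sum_{i\ge2}\big(b(y,v_i)u_i+b(y,u_i)v_i\big)\]
equals $v_1+Q(y_1)u_1$, and $\vert Q(y_1)\vert\le m/4$. Thus $\vert v_1\vert\le c(m)/\vert u_1\vert$.
\end{proof}

\begin{lemma}\label{shorten}
Let $M$ be a lattice of rank $n$ with a majorant, containing $n$ independent small vectors. Let $e,v\in M$ be isotropic, with $e$ small and $t=b(v,e)\ne0$. Then there is $x\in M\cap e^\perp$ with $\vert E_{e,x}v\vert\preceq\vert t\vert$.
\end{lemma}
\begin{proof}
Let $x_1,\ldots,x_n$ be the small vectors, with $b(e,x_1)\ne0$. Then $\vert e\vert\succeq1$, and the small vectors $b(e,x_1)x_i-b(e,x_i)x_1$ span $e^\perp$. Put $v_0=tJe/\vert e\vert^2$ and write $v=E_{e,y}v_0$ with $y\in e^\perp$ real. Choose $x\in M\cap e^\perp$ with $x+y$ small, and apply~\eqref{eich} to $E_{e,x}v=E_{e,x+y}v_0$.
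\end{proof}

In the two sieve lemmas, $c$ depends only on $k$, $D$ and $\varepsilon>0$. All polynomials have $k$ variables and degree at most $D$.

\begin{lemma}\label{sieve1}
Let $Z$ be a positive integer and $g_0$ a non-zero rational polynomial. For some of the primes $p\mid Z$, let $g_p$ be a non-zero polynomial over $\F_p$ of degree less than $p$. Then there is $x\in\Z^k$ with $\Vert x\Vert\le cZ^\varepsilon$ at which none of these polynomials vanishes.
\end{lemma}
\begin{proof}
We choose the coordinates one at a time, keeping each polynomial non-zero. So we may assume $k=1$. Let $\omega$ be the number of prime factors of $Z$. By inclusion and exclusion, at least $T(D+1)^{-\omega}-(D+1)^\omega$ integers of $[1,T]$ avoid the roots of all the $g_p$. This exceeds $D$ for $T=(D+1)^{2\omega+2}$, and this $T$ is at most $cZ^\varepsilon$.
\end{proof}

\begin{lemma}\label{sieve2}
Let $f_1,f_2,g$ be non-zero integer polynomials with coefficients at most $Z$ in absolute value, with $f_1$ and $f_2$ coprime over $\Q$. Let $Z_1\le Z$ be a positive integer. Call a prime $p$ admissible if $p>2D$ and the polynomial $f_1$ is non-zero modulo $p$. Then there is $x\in\Z^k$ with $\Vert x\Vert\le cZ^\varepsilon$ and $f_1(x)g(x)\ne0$ such that, for every admissible $p$:
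\begin{enumerate}
\item[(i)] $p$ does not divide both $f_1(x)$ and $f_2(x)$;
\item[(ii)] if $p\mid Z_1$, then $p\nmid f_1(x)$, and also $p\nmid g(x)$ unless the polynomial $g$ is zero modulo $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
We apply Lemma~\ref{sieve1} three times, with a sufficiently small exponent and to moduli of size at most $cZ^c$. First choose $a\in\Z^k$ satisfying $f_1(a)g(a)\ne0$ and (ii).

The polynomials $f_1(a+ty)$ and $f_2(a+ty)$ are coprime in $\Q[t,y]$. Indeed $y\mapsto a+ty$ defines an automorphism of $\Q[t^{\pm1},y]$, and $t$ does not divide the first polynomial. Their resultant in $t$ gives a non-zero $r\in\Z[y]$ in the ideal they generate in $\Z[t,y]$, with degree at most $c$ and coefficients at most $cZ^c$. (If $f_1$ or $f_2$ is constant, take that constant.)

Next choose $y\in\Z^k$ with $r(y)\ne0$ and with $p\nmid f_1(a+y)$ for every admissible $p\mid f_1(a)$. Then $f_1(a+ty)\in\Z[t]$ is non-zero modulo every admissible prime. Finally choose $t\in\Z$ such that $x=a+ty$ satisfies $f_1(x)g(x)\ne0$, (ii), and $p\nmid f_1(x)$ for every admissible $p\mid r(y)$. A common factor of $f_1(x)$ and $f_2(x)$ divides $r(y)$, so (i) holds.
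\end{proof}

\subsection{The hyperbolic planes}
We now start the proof of Theorem~\ref{thm4}. By~\eqref{hyp}, we have $\det L\le R^{2n+2}$, and the non-zero vectors of $L^\#$ have norm at least $R^{-2}$. By Mahler's transference theorem, $L$ has a basis of small vectors for each majorant. Its covering radius $r$ is therefore $\preceq1$.

Take five orthonormal eigenvectors $w_i$ of $J$, with both eigenvalues occurring, and vectors of $L$ within distance $r$ of the $100rw_i$. These span a nondegenerate indefinite sublattice of rank $5$ and volume $\preceq1$, which is isotropic by Meyer's theorem. Lemma~\ref{siegel} gives a non-zero isotropic $e\in L$, small for $\vert\cdot\vert$. In the same way there is a non-zero isotropic $e_1\in L$, small for $\vert\cdot\vert'$. Write $b(e_1,L)=\delta\Z$ with $1\le\delta\preceq1$.

Let $\mu$ be the product of the primes $p$ such that $b$ has rank at most $4$ on $L/pL$. Since $\mu^{n-4}$ divides $\det L$, we have $\mu\le R^{12}$. Put $q=(4n)!$. Choose $x\in L$, small for $\vert\cdot\vert$, with $b(e,x)\ne0$, and define
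\[f=q\mu\delta\big(b(e,x)x-Q(x)e\big),\qquad N=b(e,f).\]
Then $f$ is isotropic and small for $\vert\cdot\vert$, and $N\preceq1$ is a positive multiple of $q\mu\delta$. Put
\[K=L\cap\{e,f\}^\perp\quad\text{and}\quad M=(\Z e\oplus\Z f)\perp K.\]
The lattice $M$ is the kernel of the map $x\mapsto(b(x,e),b(x,f))\bmod N$ on $L$. So $NL\subset M$, $[L:M]\le N^2$ and $\det K\le N^2\det L$. In particular $M$ contains $n$ independent small vectors for each majorant. Projecting them shows that $K$, of rank $m=n-2$, has a basis $k_1,\ldots,k_m$ of vectors small for $\vert\cdot\vert$. We write $\Gamma_p=\Gamma_p(M)$.

\begin{lemma}\label{planes}
There are isotropic vectors $e'\in e+NM$ and $f'\in f+NM$, small for $\vert\cdot\vert'$, such that $b(e',f')=N$.
\end{lemma}
\begin{proof}
Put $e_2=Ne_1\in M$, so that $N^3\in b(e_2,M)$. Let $\Omega_p$ be the open set of all $v\in e+NM_p$ with $b(v,M_p)=N\Z_p$. When $p\mid N$ the second condition follows from the first. We look for a positive integer $t\preceq1$ such that each $\Omega_p$ contains an isotropic vector $v$ with $b(v,e_2)=t$.

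For $x\in K$, the vector $v_x=e+Nx-NQ(x)f$ is isotropic and lies in $e+NM$. The ideal generated by the integers $b(v_x,e_2)$ contains $b(e,e_2)$, and also $2Nb(x,e_2)$ and $2NQ(x)b(f,e_2)$ for all $x\in K$. Choose a small $x_0\in K$ with $\nu=\vert Q(x_0)\vert\ne0$. The ideal then contains $2N\nu\,b(M,e_2)$, and hence $2N^4\nu$. For each $p\mid N$, some $t_p=b(v_x,e_2)$ therefore divides $2N^4\nu$ in $\Z_p$. Choose $1\le t\le2N^5\nu$ with $t/t_p\in1+N\Z_p$ for all $p\mid N$. At such a prime, $v=(t/t_p)v_x$ is as required.

If $p\nmid N$, then $p$ is odd and $M_p=L_p$ has rank at least $5$ modulo $p$. There is an isotropic $f_2\in M_p$ with $b(e_2,f_2)=1$. The orthogonal complement of $e_2$ and $f_2$ has rank at least $3$ modulo $p$, so it contains an isotropic $w$ with $b(w,M_p)=\Z_p$. We take $v=tf_2+w$.

Fix a rational isotropic $v_0$ with $b(v_0,e_2)=t$. By \S~\ref{sub21}, the set of $x\in e_2^\perp\otimes\Q_p$ with $E_{e_2,x}v_0\in\Omega_p$ is non-empty for every $p$. It is open, and for almost all $p$ it contains $M_p\cap e_2^\perp$. The Chinese remainder theorem gives an isotropic $e'\in e+NM$ with $b(e',M)=N\Z$ and $b(e',e_2)=t$. Since $e'/N\in M^\#$, these properties are preserved by the transvections $E_{e_2,x}$ with $x\in M\cap e_2^\perp$. By Lemma~\ref{shorten} we may take $e'$ small for $\vert\cdot\vert'$.

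Write $b(e',f)=Nd_0$, so that $d_0\equiv1\bmod N$. Choose $y\in M$ with $b(e',y)=N$ and put $f''=f+(1-d_0)y$. Then $b(e',f'')=N$ and $N^2\mid Q(f'')$. The vector $f'=f''-N^{-1}Q(f'')e'$ is isotropic, lies in $f+NM$ and satisfies $b(e',f')=N$. A second use of Lemma~\ref{shorten}, with transvections $E_{e',x}$, makes it small.
\end{proof}

As $e'/N$ and $f'/N$ belong to $M^\#$, we get a second splitting $M=(\Z e'\oplus\Z f')\perp K'$. Here $\det K'=\det K$, and $K'$ has a basis of vectors small for $\vert\cdot\vert'$.

\subsection{The unimodular lattice}
Consider
\[\Lambda=\{(y',y)\in K'^\#\times K^\#\,;\ y-y'\in M\},\]
with the quadratic form $Q(y)-Q(y')$, which takes integer values on it. Let $\pi\colon\Lambda\to K^\#$ be the second projection. For $y\in K^\#$, the numbers $b(y,e')$ and $b(y,f')$ are multiples of $N$, so the orthogonal projection $y'$ of $y$ to $K'_\Q$ satisfies $(y',y)\in\Lambda$. Thus $\pi$ is onto, with kernel $K'$. It follows that $K'\times K$ has index $\det K$ in $\Lambda$, and that $\Lambda$ is unimodular. We view $K$ and $K'$ as primitive sublattices of $\Lambda$.

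For a Lagrangian $F$ of $\Lambda$, put $d(F)=[K^\#:\pi F]$, or $d(F)=0$ if this index is infinite. The next lemma records the fact that $K$ and $K'$ come from the same lattice $M$.

\begin{lemma}\label{start}
The lattice $\Lambda$ has a Lagrangian $F_0$ such that one of the two numbers $\pm d(F_0)$ is a square in $\Z_p^\times$ for all $p\mid N$.
\end{lemma}
\begin{proof}
Write $e'=d_0e+N\beta f+Nz$ with $\beta\in\Z$ and $z\in K$. Then $d_0\beta+Q(z)=0$. Let $g$ be the largest integer such that $g\mid d_0$ and $z\in gK$. It is prime to $N$. It is also prime to $\beta$, because $b(e',M)=N\Z$. Hence $g^2\mid d_0$.

Let $\Pi=M\cap(\Q e'+\Q f)$ and $F_0=\{(y',y)\in\Lambda\,;\ y'-y\in\Pi\}$. This subgroup is primitive. It is totally isotropic, since a relation $y'-\lambda'e'=y+\lambda f$ gives $Q(y')=Q(y)$. A vector $y\in K^\#$ lies in $\pi F_0$ if and only if $b(y+w,e')=0$ for some $w\in\Pi$. Indeed $b(y+w,f')\in N\Z$, so we can then make $y+w$ orthogonal to $f'$ by adding an integer multiple of $e'$ to $w$.

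The group $\Pi$ has the basis $f$, $(e'-N\beta f)/g$, so $b(\Pi,e')=(Nd_0/g)\Z$. The condition on $y$ becomes $b(y,z/g)\equiv0\bmod d_0/g^2$. No prime factor of $d_0/g$ divides $z/g$ in $K$. Thus $F_0$ has rank $m$ and $d(F_0)=\vert d_0\vert/g^2$. We conclude because $d_0\equiv1\bmod N$ and $8\mid N$.
\end{proof}

Give $K_\R$ the norm $y\mapsto\min_{\lambda\in\R}\vert y+\lambda e\vert$. It is the quotient majorant of $e^\perp/\R e$. Since $b(y,f)=0$, a relation $y=\bar y+\lambda e$ gives $\vert\lambda\vert\le\vert\bar y\vert\vert f\vert/N$. So this norm agrees with $\vert\cdot\vert$ on $K_\R$ up to a factor $\preceq1$. Define a majorant of $K'$ in the same way from $\vert\cdot\vert'$ and $e'$. Their product is a majorant of $\Lambda$.

\begin{lemma}\label{basis}
The lattice $\Lambda$ has a hyperbolic basis $(u_i,v_i)$ of small vectors such that the exterior product of any $m$ of them has norm $\preceq\rho^m$, and such that $F_0$ has a basis congruent to $(v_1,\ldots,v_m)$ modulo $q\Lambda$.
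\end{lemma}
\begin{proof}
Let $G\subset K^\#$ have rank $j$. The subgroup $G+\Z e/N$ of $M^\#$ has volume $\vert e\vert\vol G/N$ for $\vert\cdot\vert$, and it meets $L^\#$ in a subgroup of index at most $N^2$. By~\eqref{hyp}, we get $\vol G\succeq\rho^{-j}$. The same holds in $K'^\#$. For $G\subset\Lambda$ of rank $j$ we deduce
\[\vol G\ge\vol(G\cap K')\vol(\pi G)\succeq\rho^{-j}.\]
Take the basis given by Lemma~\ref{reduced}. The case $j=1$ shows that its vectors are small. The product of all $2m$ norms is at most $c(m)$. The case $j=m$, applied to the complementary vectors, shows that any product of $m$ norms is $\preceq\rho^m$.

Some isometry of $\Lambda$ maps $\bigoplus_i\Z v_i$ onto $F_0$. In our basis, the isometry group of $\Lambda$ is a matrix group depending only on $m$, and its image modulo $q$ is finite. So this isometry is congruent modulo $q$ to one with entries at most $c(n)$. Applying the latter to the basis gives the congruence and preserves the estimates.
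\end{proof}

\subsection{The Lagrangian}
Our aim in this part is the following statement.

\begin{lemma}\label{lagr}
There are a Lagrangian $F$ of $\Lambda$ and an integer $d$, prime to $\det K$ and congruent to $1$ modulo $N$, such that $K^\#/\pi F$ is cyclic of order $\vert d\vert$ and $\vol F\preceq\rho^m$.
\end{lemma}

For a rational alternating matrix $S$ of size $m$, put $z_i(S)=v_i+\sum_jS_{ij}u_j$. Let $F_S$ be the Lagrangian whose rational span is generated by these vectors. The matrices $V=(b(v_i,k_j))$ and $U=(b(u_i,k_j))$ have entries $\preceq1$. Define
\[P(S)=\det\big(b(z_i(S),k_j)\big)=\det(V+SU).\]
For $x,y\in\Z^m$ write $x\wedge y=x\,\tr y-y\,\tr x$. Suppose that
\begin{equation}\label{normal}
S=S_0+\sum_{k=1}^l\frac{s_k}{r_k}\,x_k\wedge y_k,
\end{equation}
where $S_0$ is integral and alternating, the fractions are in lowest terms, and $x_1,y_1,\ldots,x_l,y_l$ are part of a basis of $\Z^m$. Every rational alternating matrix can be written in this way with $S_0=0$. In a new hyperbolic basis $(u_i',v_i')$, depending only on $S_0$ and the $x_k,y_k$, the Lagrangian $F_S$ has the basis
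\begin{equation}\label{explicit}
r_kv'_{2k-1}+s_ku'_{2k},\quad r_kv'_{2k}-s_ku'_{2k-1}\quad(k\le l),\qquad v'_j\quad(j>2l).
\end{equation}
Hence $\bigwedge^mF_S$ is generated by $(r_1\cdots r_l)^2z_1(S)\wedge\cdots\wedge z_m(S)$, and $d(F_S)=\vert\Phi\vert$ with
\[\Phi=(r_1\cdots r_l)^2P(S).\]
By~\eqref{explicit}, $\Phi$ is an integer polynomial in the $r_k$ and $s_k$.

By Lemma~\ref{basis}, we have $F_0=F_{S^*}$, where the entries of $S^*$ lie in $q\Z_p$ for every $p\mid q$. Write $S^*$ in the form~\eqref{normal} with $S_0=0$, and let $\Phi^*$ be the corresponding polynomial. After changing the sign of $k_1$ if necessary, Lemma~\ref{start} says that its value at the fractions defining $S^*$ is a square in $\Z_p^\times$ for all $p\mid N$. In particular $P\ne0$.

The polynomial $t\mapsto P(S+t\,x\wedge y)$ has degree at most $2$. Let $\Delta(S,x,y)$ be its discriminant as a polynomial of formal degree $2$. When $P(S)\ne0$, put $G=U(V+SU)^{-1}$ and $G_{xy}=\tr xGy$. Then
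\[P(S+t\,x\wedge y)=P(S)\big(1+t(G_{yx}-G_{xy})+t^2(G_{xx}G_{yy}-G_{xy}G_{yx})\big),\]
so $\Delta=P(S)^2\big((G_{xy}+G_{yx})^2-4G_{xx}G_{yy}\big)$. The matrix $G+\tr G$ is congruent to $\tr VU+\tr UV$, which is the Gram matrix of $K$. Therefore $\Delta$ is a non-zero polynomial.

\begin{lemma}\label{local}
Let $p$ be a prime number.
\begin{enumerate}
\item[(i)] If $p\mid q$, then $P(S)$ is a square in $\Z_p^\times$ for every integral $S\equiv0\bmod q$.
\item[(ii)] If $p\nmid q$, then the polynomial $P$ is non-zero modulo $p$.
\item[(iii)] If $p\nmid q$, $p\mid N$ and the polynomial $\Delta$ is zero modulo $p$, then $P$ is a square in $\F_p[S]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $p\mid q$ the denominators $r_k$ of $S^*$ are $p$-adic units, so $P(S^*)$ is a square in $\Z_p^\times$. As $P(S)\equiv P(S^*)\bmod q\Z_p$ and $8\mid q$, we get (i).

If $p\mid N$, then $\Phi^*$ is non-zero modulo $p$, which gives (ii) in this case. If $p\nmid N$, the image $\bar K$ of $K$ in $\Lambda\otimes\overline{\F}_p$ has dimension $m$ and is not totally isotropic, since $p\nmid\mu$. By Witt's extension theorem, there is a hyperbolic basis $(u_i',v_i')$ of this space such that $\bar K$ is spanned by vectors $u_i'+\lambda_iv_i'$ with $\lambda_1=1$. So $\bar K$ is transversal to both $\langle v_1',v_2',\ldots,v_m'\rangle$ and $\langle u_1',v_2',\ldots,v_m'\rangle$. These lie in the two different families of maximal isotropic subspaces. Each family is an irreducible variety, and the spans of the $z_i(S)$ fill a non-empty open subset of one of them. Thus one of these spans is transversal to $\bar K$, which means that $P(S)\ne0$.

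Under the assumptions of (iii), $P$ has zero discriminant modulo $p$ in each variable $S_{ij}$. If $P$ involves this variable, with leading coefficient $a$, then $4aP$ is a square and $a$ does not involve it. So every irreducible factor of $P$ has even multiplicity, and $P=\lambda h^2$ with $\lambda\in\F_p^\times$. The polynomial $\Phi^*/\lambda$ is then the square of a rational function, hence of a polynomial. Since $\Phi^*$ takes a non-zero square value in $\F_p$, the constant $\lambda$ is a square.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lagr}]
The polynomials $P(S)$ and $P(S+x\wedge y)$ are coprime in $\Q[S,x,y]$. Indeed, a common factor is a polynomial $h(S)$ such that $h(S-x\wedge y)$ divides $P(S)$. Then $h$ is invariant under all the translations by $x\wedge y$, so it is constant.

We apply Lemma~\ref{sieve2} to
\[f_1=P(qS),\qquad f_2=P(qS+x\wedge y),\qquad g=\Delta(qS,x,y),\qquad Z_1=N.\]
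Here $D=2n$ and $Z\le c(n)R^{c(n)}$, and every prime $p\nmid q$ is admissible by Lemma~\ref{local}. Taking $\varepsilon$ small in terms of $n$, we obtain $S_0\equiv0\bmod q$ and $x,y$ with entries at most $c(n)R^{1/n}$. As $\Delta(S_0,x,y)\ne0$, we can write $x\wedge y=\lambda\,x_1\wedge y_1$, where $\lambda$ is a non-zero integer and $x_1,y_1$ are part of a basis of $\Z^m$. Consider the integral binary quadratic form
\[\varphi(r,s)=r^2P\Big(S_0+\frac sr\,x_1\wedge y_1\Big).\]
Its discriminant is $\Delta_0=\Delta(S_0,x,y)/\lambda^2\ne0$. No prime $p\nmid q$ divides both $\varphi(1,0)$ and $\varphi(1,\lambda)$.

The form $\varphi$ represents $1$ over $\Z_p$ for every $p\mid N$. Indeed, if $p\mid q$, or if the polynomial $\Delta$ is zero modulo $p$, then $\varphi(1,0)=P(S_0)$ is a square in $\Z_p^\times$, by Lemma~\ref{local} and Lemma~\ref{sieve2}~(ii). Otherwise $p\nmid2\Delta_0$, and $\varphi$ represents every unit. Choose $1\le r_0,s_0\le N$ with $\varphi(r_0,s_0)\equiv1\bmod N$.

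Now apply Lemma~\ref{sieve2} again, with $D=2$, to
\[f_1=r_0+Nt_1,\qquad f_2=s_0+Nt_2,\qquad g=\varphi(f_1,f_2),\qquad Z_1=\vert\Delta_0\vert\det K.\]
Every prime $p\nmid N$ is admissible, and $g$ is non-zero modulo such a prime. With $\varepsilon$ small in terms of $n$, we obtain integers $r\ne0$ and $s$ with $\vert r\vert,\vert s\vert\preceq1$ and $d=\varphi(r,s)\equiv1\bmod N$. The integers $r,s$ are coprime and $d$ is prime to $\Delta_0\det K$. At the primes dividing $N$ both facts follow from the congruence, and at the others they follow from the lemma.

Let $F=F_S$ with $S=S_0+(s/r)x_1\wedge y_1$, so that $d(F)=\vert d\vert$. Since $x_1\wedge y_1$ has rank $2$, each minor of $S$ is a polynomial of degree at most $2$ in $s/r$. Its coefficients are at most $c(n)(R^{2/n})^m\le c(n)R^2$. The coordinates of $r^2z_1(S)\wedge\cdots\wedge z_m(S)$ are therefore $\preceq1$, and Lemma~\ref{basis} gives $\vol F\preceq\rho^m$.

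Finally, by~\eqref{explicit}, the group $K^\#/\pi F$ is the cokernel of a matrix whose entries are integer polynomials in $r,s$ and whose determinant is $\pm\varphi(r,s)$. Suppose that this matrix has corank at least $2$ modulo some prime $p\mid d$. Then its adjugate is zero modulo $p$, so both partial derivatives of $\varphi$ vanish modulo $p$ at the primitive vector $(r,s)$. This forces $p\mid\Delta_0$, which is excluded. Hence the group is cyclic.
\end{proof}

\subsection{The isometry}
Let $F$ and $d$ be given by Lemma~\ref{lagr}. The map $\pi$ is injective on $F$, and $F$ is totally isotropic. Since $K$ is nondegenerate, $F_\Q$ is the graph of an isometry $\sigma\colon K'_\Q\to K_\Q$. Computing the volume of a graph, we find
\[\vol F\ge\Vert\sigma^{-1}\Vert_{\mathrm{op}}\vol(\pi F)=\Vert\sigma\Vert_{\mathrm{op}}\vert d\vert/\sqrt{\det K}.\]
Consequently
\begin{equation}\label{key}
\vert d\vert\,\Vert\sigma\Vert_{\mathrm{op}}\preceq\rho^m\sqrt{\det L}.
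\end{equation}
Extend $\sigma$ to an isometry $\tau$ of $L_\Q$ by putting $\tau e'=de$ and $\tau f'=f/d$.

\begin{lemma}\label{bruhat}
There are $x\in K_\Q$ and $x'\in K'_\Q$ such that $E_{f,x}\,\tau\,E_{e',x'}$ lies in $\Gamma_p$ for every prime $p$.
\end{lemma}
\begin{proof}
Suppose first that $p\nmid d$. Then $\pi F_p=K_p^\#$. So $\sigma^{-1}$ maps $K_p^\#$ into $K_p'^\#$, and $\sigma^{-1}y-y\in M_p$ for all $y\in K_p^\#$. This map is onto because $\det K=\det K'$. Moreover $(de-e')/N$ and $(f/d-f')/N$ belong to $M_p$, since $d\equiv1\bmod N$. Thus $\tau\in\Gamma_p$, and every pair $(x,x')\in K_p\times K'_p$ works at $p$. By the Chinese remainder theorem, it only remains to find a $p$-adic solution at each prime $p\mid d$.

For such a prime, $M_p$ is unimodular and $\Gamma_p$ is its whole isometry group. The lattices $K_p$ and $K''=\sigma K'_p$ are unimodular, and $\pi F_p=K_p\cap K''$. By duality, $(K_p+K'')/K_p$ is isomorphic to $\Z_p/d\Z_p$. It is generated by some $a/d\in K''$ with $a\in K_p$ primitive. As $Q(a)\in d^2\Z_p$ and $dK_p\subset K''$, Hensel's lemma lets us take $a$ isotropic, after changing it modulo $d^2K_p$. Choose an isotropic $a^*\in K_p$ with $b(a,a^*)=1$, and write $K_p=\langle a,a^*\rangle\perp T$. Then $K_p\cap K''=\langle a,da^*\rangle\perp T$, by duality again, and $K''=\langle a/d,da^*\rangle\perp T$. With $f_1=f/N$ we have
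\[M_p=\langle e,f_1,a,a^*\rangle\perp T\quad\text{and}\quad\tau M_p=\langle de,f_1/d,a/d,da^*\rangle\perp T.\]
By~\eqref{eich}, the isometry $E_{f_1,a/d}E_{e,da^*}$ fixes $T$ and acts by
\[de\mapsto de+a,\qquad f_1/d\mapsto a^*,\qquad a/d\mapsto-e,\qquad da^*\mapsto da^*-f_1.\]
So it maps $\tau M_p$ onto $M_p$. Since $E_{e,da^*}\tau=\tau E_{e',\sigma^{-1}a^*}$, the pair $x=a/(Nd)$, $x'=\sigma^{-1}a^*$ is a solution at $p$.
\end{proof}

\subsection{Conclusion}\label{concl}
Translating $x$ by $K$ and $x'$ by $K'$ preserves the conclusion of Lemma~\ref{bruhat}. We may therefore assume that $x$ is small for $\vert\cdot\vert$ and that $x'$ is small for $\vert\cdot\vert'$. The isometry $\gamma=E_{f,x}\tau E_{e',x'}$ preserves $L$, because $M\subset L\subset M^\#$. By~\eqref{eich}, we have $\vert E_{f,x}v\vert\preceq\vert v\vert$ and $\vert E_{e',x'}v\vert'\preceq\vert v\vert'$ for all $v\in L_\R$. Decomposing $v$ along $e'$, $f'$ and $K'_\R$ gives
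\[\vert\tau v\vert\preceq(\vert d\vert+\Vert\sigma\Vert_{\mathrm{op}})\vert v\vert'.\]
Both terms of the sum are at least $1$, so~\eqref{key} completes the proof of Theorem~\ref{thm4}.\qed

\medskip
Let us deduce Theorem~\ref{thm1}. Take $L=\Z^n$ with $Q(x)=\tr xAx$, and let $X_0$ be any equivalence between $A$ and $B$. Let $A_+$ and $B_+$ be the positive square roots of $A^2$ and $B^2$. The formulas
\[\vert x\vert^2=2\,\tr xA_+x\quad\text{and}\quad\vert X_0x\vert'^{\,2}=2\,\tr xB_+x\]
define two majorants of $L$. Put $R=\rho=\sqrt{2nH}$. The canonical basis has norms at most $R$ for $\vert\cdot\vert$, and so do the columns of $X_0$ for $\vert\cdot\vert'$. A subgroup $G\subset L^\#$ of rank $j$ pairs with some $j$ vectors of such a basis with a non-zero integer determinant. Hence $\vol G\ge R^{-j}$, and~\eqref{hyp} holds for both majorants. Also, by Cramer's rule and Hadamard's inequality,
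\begin{equation}\label{cramer}
\Vert x\Vert\le R^{n-1}\vert x\vert/\sqrt{\det L}\quad\text{for all }x\in\R^n.
\end{equation}
If $A$ is definite, the two majorants coincide and $\Vert X_0\Vert\le R^n$. If $A$ is indefinite and $n\ge5$, let $\gamma$ be given by Theorem~\ref{thm4} and put $X=\gamma X_0$. Then $\tr XAX=B$, and the columns of $X$ have norm at most $c(n)R^{n+C+1}\sqrt{\det L}$ for $\vert\cdot\vert$. By~\eqref{cramer} we get $\Vert X\Vert\le c(n)R^{2n+C}$, which is the required bound.

\subsection{Proof of Theorem~\ref{thm3}}
We may assume that $A$ is indefinite and $n\ge5$. Keep the notation of \S~\ref{concl}, with $H=\Vert A\Vert$, and write $\vert\cdot\vert_0$ for the majorant attached to $A$. The majorants of $L$ form a connected manifold, the symmetric space of the real orthogonal group. For a majorant, let $\alpha\ge1$ be the maximum of $1/\vol G$ over the subgroups $G$ of $L$. Locally, $\log\alpha$ is the maximum of finitely many smooth functions. The following lemma is in the spirit of Grayson's reduction theory~\cite{gra}.

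\begin{lemma}\label{path}
If $T>2$, any two majorants with $\alpha\le T/2$ can be joined by a path along which $\alpha\le T$.
\end{lemma}
\begin{proof}
Consider a majorant with $\alpha>1$, and call $G$ extremal if $\vol G=1/\alpha$. The inequality $\vol(G\cap G')\vol(G+G')\le\vol G\vol G'$ shows that there is a least extremal subgroup $G_0$, and $G_0\ne\{0\}$. We claim that $b(G_0,G)=0$ for every extremal $G$. Otherwise $b$ induces a nondegenerate integral pairing between the non-zero groups $G_0/(G_0\cap G^\perp)$ and $G/(G\cap G_0^\perp)$. The product of their volumes is then at least $1$. But the first volume is less than $1$ and the second is at most $1$, a contradiction.

Twist the majorant by the isometry which is $\exp(s)$ on the span of $G_0$, $\exp(-s)$ on the span of $JG_0$, and the identity on their orthogonal complement. Each extremal $G$ satisfies $G_0\subset G\subset G_0^\perp$, so its volume is multiplied by $\exp(s\rk G_0)$. We thus have a tangent vector, of bounded length for the invariant metric, along which $\log\vol G$ has derivative at least $1$ for every extremal $G$.

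A partition of unity now gives a bounded smooth vector field which vanishes where $\alpha\le T/2$. Along its flow $\alpha$ never increases, and $\log\alpha$ decreases at rate at least $1/2$ where $\alpha\ge T$. This flow pushes any path between the two majorants into the region $\alpha\le T$, and it fixes the endpoints.
\end{proof}

For $\vert\cdot\vert_0$ we have $\alpha\le R^n$, because $L\subset L^\#$. Put $T=2R^n$. A primitive subgroup $G$ of $L^\#$ satisfies $\vol(L\cap G^\perp)=\vol G\sqrt{\det L}$. So every majorant with $\alpha\le T$ satisfies~\eqref{hyp} with $\rho=1$ and with $R$ replaced by $T\sqrt{\det L}\le2R^{2n}$. By Theorem~\ref{thm4}, there is a number $\Theta\le c(n)R^{2n(C+1)}$ with the following property. For each such majorant $\vert\cdot\vert$, some isometry $\gamma$ of $L$ satisfies $\Theta^{-1}\vert x\vert\le\vert\gamma x\vert_0\le\Theta\vert x\vert$ for all $x$.

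Let $\xi\in\mathrm{O}_A(\Z)$. By Lemma~\ref{path}, there are majorants $\vert\cdot\vert_0,\vert\cdot\vert_1,\ldots,\vert\cdot\vert_k=\vert\xi\cdot\vert_0$ with $\alpha\le T$, each within a factor $2$ of the next. Attach to them isometries $\gamma_i$ as above, with $\gamma_0=1$ and $\gamma_k=\xi$. Then $\xi$ is the product of the elements $\gamma_{i+1}\gamma_i^{-1}$, whose operator norms for $\vert\cdot\vert_0$ are at most $2\Theta^2$. By~\eqref{cramer}, their entries are at most $2\Theta^2R^n$. This proves Theorem~\ref{thm3}.\qed

\subsection{}
Theorems~\ref{thm1} and~\ref{thm2} give $n-1\le\kappa(n)\le n+C$ for all $n\ge3$. The constant $C$ can be computed by following \S~\ref{sec4}. We have not tried to make it small, and we claim no improvement on the upper bounds of~\cite{lm} for small $n$. The exact value of $\kappa(n)$ remains open.

\begin{thebibliography}{CGL}

\bibitem[Cal]{cal} I. Calder\'on. $S$-integral quadratic forms and homogeneous dynamics. arXiv:2202.10257.

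\bibitem[Cas]{cas} J.~W.~S. Cassels. Bounds for the least solutions of homogeneous quadratic equations. \emph{Proc. Cambridge Philos. Soc.} 51. 1955. p. 262--264.

\bibitem[CGL]{cgl} W.~K. Chan, H. Gao and H. Li. Explicit result on equivalence of rational quadratic forms avoiding primes. arXiv:2008.00850.

\bibitem[Di1]{di1} R. Dietmann. Small solutions of quadratic Diophantine equations. \emph{Proc. London Math. Soc.} 86. 2003. p. 545--582.

\bibitem[Di2]{di2} R. Dietmann. Polynomial bounds for equivalence of quadratic forms with cube-free determinant. \emph{Math. Proc. Cambridge Philos. Soc.} 143. 2007. p. 521--532.

\bibitem[Ei]{ei} M. Eichler. \emph{Quadratische Formen und orthogonale Gruppen}. Springer. 1952.

\bibitem[Ek]{ek} T. Ekedahl. An infinite version of the Chinese remainder theorem. \emph{Comment. Math. Univ. St. Paul.} 40. 1991. p. 53--59.

\bibitem[Ga]{ga} \'E. Gaudron. Adelic approximation on spheres. arXiv:2403.11714.

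\bibitem[GR]{gr} \'E. Gaudron and G. R\'emond. Espaces ad\'eliques quadratiques. \emph{Math. Proc. Cambridge Philos. Soc.} 162. 2017. p. 211--247.

\bibitem[Gr]{gra} D.~R. Grayson. Reduction theory using semistability. \emph{Comment. Math. Helv.} 59. 1984. p. 600--634.

\bibitem[KV]{kv} A. Kamber and P.~P. Varj\'u. Lifting all elements in $\mathrm{SL}_n(\Z/q\Z)$. arXiv:2310.10269.

\bibitem[Kn]{kn} M. Kneser. Klassenzahlen definiter quadratischer Formen. \emph{Arch. Math.} 8. 1957. p. 241--250.

\bibitem[LM]{lm} H. Li and G.~A. Margulis. Effective estimates on integral quadratic forms: Masser's conjecture, generators of orthogonal groups, and bounds in reduction theory. \emph{Geom. Funct. Anal.} 26. 2016. p. 874--908.

\bibitem[Ma]{ma} D.~W. Masser. Search bounds for Diophantine equations. In \emph{A panorama of number theory or the view from Baker's garden}. Cambridge Univ. Press. 2002. p. 247--259.

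\bibitem[Ni]{ni} V.~V. Nikulin. Integral symmetric bilinear forms and some of their applications. \emph{Math. USSR Izv.} 14. 1980. p. 103--167.

\bibitem[Si]{si} C.~L. Siegel. Zur Theorie der quadratischen Formen. \emph{Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II}. 1972. p. 21--46.

\end{thebibliography}
\end{document}
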